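\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\second}{II}

\title[Marked length rigidity and minimal volume]{Marked length rigidity and minimal volume for dispersing billiards in all dimensions}
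\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Euclidean or hyperbolic billiard table with convex scatterers is the unique minimizer of volume among all Riemannian manifolds with boundary whose shortest reflected paths are at least as long. In particular, Sinai tables of any dimension are determined by their enriched marked length spectrum. We consider closed paths as well as paths with prescribed endpoints.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Otal \cite{Ot} and Croke \cite{Cr} states that a negatively curved metric on a closed surface is determined by its marked length spectrum, the function that assigns to each free homotopy class the length of its shortest curve. Croke and Dairbekov \cite{CD} later proved a companion inequality: if all of these lengths increase, then so does the area. Both statements are conjectured to hold in every dimension \cite{BK,CDS}. Beyond surfaces, however, the principal published results are either local \cite{GL} or take one of the two metrics to be locally symmetric \cite{BCG,Ha}.

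Our subject is the same pair of questions for \emph{billiards}. A table $Q$ is obtained by removing convex scatterers from a flat or hyperbolic manifold. The main example is a Sinai table, the complement of finitely many disjoint convex bodies in a flat torus. The role of a homotopy class is played by an \emph{itinerary}, which lists the scatterers that a closed path must touch, in order. The marked length spectrum records the length of the shortest path with each itinerary. It contains the lengths of the periodic billiard trajectories, and also those of shortest paths that slide along a scatterer. Following Finamore and Leguil \cite{FL}, we call it \emph{enriched}. The definition makes sense on any Riemannian manifold with boundary.

\emph{Our main result is that, in every dimension, a Riemannian manifold whose enriched marked length spectrum is at least that of a table $Q$ has at least the volume of $Q$, with equality only if it is isometric to $Q$.} This is Theorem~\ref{thm:periodic}. Nothing is assumed about the curvature of the competing manifold or the shape of its boundary, and it need not be close to $Q$ or homeomorphic to it. The table may have corners or infinite horizon. It follows that \emph{Sinai tables of any dimension are determined by their enriched marked length spectrum} (Corollary~\ref{cor:sinai}). We also prove a version for paths with fixed endpoints (Theorem~\ref{thm:fixed}), and a rigidity theorem for conjugacies of billiard maps (Theorem~\ref{thm:conj}).

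A variational treatment of reflected trajectories is given by Wunsch, Yang and Zou \cite{WYZ}. They make the reflections part of the data of a path, compute the term that each reflection contributes to the second variation, and prove a Morse index theorem. They study a concatenation by splitting its action into a sum of two actions. Their second variation formula and index theorem identify the smooth domains with convex scatterers as those without conjugate points (Proposition~\ref{prop:index}). In our proof a similar splitting, carried out at a reflection and followed by a Legendre transform, becomes an inequality between plane waves (Lemma~\ref{lem:potential}). The convexity of the scatterers then turns this inequality into a boundary condition for a map that does not increase volume.

The closest earlier result is that of Finamore and Leguil \cite{FL}. They prove that two \emph{planar} Sinai tables with finite horizon and the same enriched spectrum are isometric, by running Otal's argument on the double of the table, a nonpositively curved surface. That method does not extend to higher dimensions. Geodesics no longer cross, and the double is no longer nonpositively curved, since its seams are totally geodesic spheres of positive curvature. For open planar dispersing billiards there are rigidity results under analyticity and symmetry assumptions \cite{DKL}. Noakes and Stoyanov \cite{NS} recover strictly convex obstacles from travelling times when the metric is known to be Euclidean. For recent progress on closed surfaces see \cite{GLP,CS}. We know of no earlier volume inequality of this kind for billiards, and of no global marked length rigidity theorem for Sinai tables of dimension three or more.

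Several of our tools are borrowed. The averaging map of Lemma~\ref{lem:center} and the bound on its Jacobian are due to Burago and Ivanov \cite{BI10,BI13}, building on \cite{Gr,BCG}. The treatment of equality in Lemma~\ref{lem:volume} follows \cite{BCG,BI10}. Defining a potential as an infimum over chains is familiar from convex analysis \cite{Ro} and from the theory of sub-actions \cite{LT}. Paths that may pass through the scatterers appear in \cite{BFK}, and Lemma~\ref{lem:reflection} is a moving plane argument in the manner of Alexandrov. The new step is the potential \eqref{eq:S} on pairs consisting of a point and a plane wave. It allows the averaging map to respect the scatterers although no correspondence between boundary points is given.

The sliding paths are used in an essential way. We do not decide whether the lengths of periodic billiard trajectories alone determine the table, a question raised in \cite{FL}. The hypotheses of Theorem~\ref{thm:conj} involve only billiard trajectories, but they include a differentiable conjugacy.

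\subsection*{Structure of the paper}
Section~\ref{sec:paths} defines tables, markings and spaces of reflected paths. Section~\ref{sec:second} relates convexity of the scatterers to the Morse index, and the enriched spectrum to periodic trajectories. In Section~\ref{sec:waves} we pair the action with plane waves and construct the comparison map. Section~\ref{sec:volume} contains the volume theorems for fixed endpoints and for closed paths, followed by the theorem on conjugacies.

\section{Spaces of reflected paths}\label{sec:paths}

Throughout, $X$ is $\RR^n$ or $\HH^n$ with $n\ge2$, and $d$ is its distance. We fix a group $\Gamma$ of isometries, possibly trivial, acting freely and properly discontinuously on $X$, and put $M=X/\Gamma$.

A \emph{Riemannian manifold with boundary} will mean the closure $N$ of a domain with Lipschitz boundary in a smooth Riemannian $n$-manifold. We always assume that $N$ is compact and connected. Distances in $N$ and in its coverings are measured along paths that stay in them.

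\subsection{Tables and markings}

\begin{definition}\label{def:table}
Let $(K_j)_{j\in J}$ be a locally finite family of distinct closed convex subsets of $X$ with nonempty interior, permuted by $\Gamma$. These are the \emph{scatterers}. Put
\[
\wt Q=X\setminus\bigcup_{j\in J}\inter K_j,\qquad Q=\wt Q/\Gamma .
\]
We call $Q$ a \emph{table} if it is a Riemannian manifold with boundary in the above sense, every \emph{face} $K_j\cap\wt Q$ is nonempty, and at least one face is compact. A \emph{Sinai table} is a table in a flat torus whose scatterers are compact and pairwise disjoint.
\end{definition}

Note that the $K_j$ cover $\pa\wt Q$ and do not meet $\inter\wt Q$. Scatterers may overlap and may be unbounded. Thus convex polytopes and bounded semi-dispersing billiards with Lipschitz boundary are tables, with $\Gamma$ trivial.

Let $N$ be a Riemannian manifold with boundary and $\phi:N\to M$ a continuous map. Pulling back $X\to M$ gives a $\Gamma$-covering $\wt N\to N$, possibly disconnected, and an equivariant lift $\wt\phi:\wt N\to X$.

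\begin{definition}\label{def:marking}
The map $\phi$ is a \emph{marking} of $N$ by the table $Q$ if
\begin{enumerate}
\item the sets $A_j=\pa\wt N\cap\wt\phi^{-1}(K_j)$ are nonempty and cover $\pa\wt N$;
\item $\phi$ has degree $1$ modulo $2$ over $\inter Q$.
\end{enumerate}
\end{definition}

The degree is defined because, by (1), $\phi(\pa N)$ misses $\inter Q$. Any homeomorphism $N\to Q$ is a marking. The table itself is marked by the identity, and its sets $A_j$ are then its faces.

\subsection{Itineraries and lengths}

It is convenient to work a little more generally. A \emph{system of mirrors} consists of a $\Gamma$-covering $\wt N\to N$, a countable $\Gamma$-set $J$, subsets $A_j\subset\wt N$, and nonempty closed convex sets $K_j\subset X$, with $A_{\gamma j}=\gamma A_j$ and $K_{\gamma j}=\gamma K_j$. Every marking gives such a system.

\begin{definition}\label{def:length}
Let $\sigma=j_1\cdots j_k$ be a word in $J$, possibly empty. A path $c$ in $\wt N$ \emph{follows} $\sigma$ if there are times $t_1\le\dots\le t_k$ with $c(t_i)\in A_{j_i}$. We write $d_N(x;\sigma;x')$ for the infimum of the lengths of paths from $x$ to $x'$ that follow $\sigma$, with $\inf\emptyset=\infty$. We define $d_X(y;\sigma;y')$ in the same way, using paths in $X$ and the sets $K_j$.

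An \emph{itinerary} is a pair $\alpha=(\gamma,\sigma)$ with $\gamma\in\Gamma$ and $\sigma$ nonempty. The \emph{enriched marked length spectrum} of $N$ is the function
\[
\ell_N(\alpha)=\inf_{x\in\wt N}d_N(x;\sigma;\gamma x).
\]
We define $\ell_X$ in the same way from $d_X$.
\end{definition}

\begin{remark}
The paths defining $d_X$ may pass through the scatterers, so $d_X\le d_Q$ and $\ell_X\le\ell_Q$. In \cite{FL} the lengths are indexed by free homotopy classes in the double of a planar table. An itinerary keeps only the order of the reflections and the total displacement, and forgets how the path winds between the scatterers.
\end{remark}

Splitting a path at its last reflection gives the addition formula
\begin{equation}\label{eq:addX}
d_X(y;\sigma j;y')=\inf_{z\in K_j}\big(d_X(y;\sigma;z)+d(z,y')\big).
\end{equation}
A reflection at an endpoint costs nothing:
\begin{equation}\label{eq:addN}
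\begin{aligned}
d_N(x;\sigma j;x')&=d_N(x;\sigma;x')&&\text{if }x'\in A_j,\\
d_N(x;j\sigma;x')&=d_N(x;\sigma;x')&&\text{if }x\in A_j.
\end{aligned}
\end{equation}

\begin{definition}\label{def:dom}
A system of mirrors is \emph{dominating} if there are $x_0\in\wt N$, $y_0\in X$ and $C\ge0$ such that
\begin{equation}\label{eq:dom}
d_X(y_0;\sigma;\gamma y_0)\le d_N(x_0;\sigma;\gamma x_0)+C
\end{equation}
for all words $\sigma$ and all $\gamma\in\Gamma$.
\end{definition}

\begin{lemma}\label{lem:anchor}
If $N$ is marked by a table $Q$ and $\ell_N\ge\ell_Q$, then the associated system of mirrors is dominating.
\end{lemma}

\begin{proof}
Let $Y=K_j\cap\wt Q$ be a compact face, and choose $x_0\in A_j$ and $y_0\in Y$. By \eqref{eq:addN},
\[
d_N(x_0;\sigma;\gamma x_0)=d_N(x_0;j\sigma;\gamma x_0)\ge\ell_N(\gamma,j\sigma)\ge\ell_Q(\gamma,j\sigma).
\]
Consider a path in $\wt Q$ from some point $y$ to $\gamma y$ that follows $j\sigma$. It meets $Y$ at a point $z$ and follows $\sigma$ afterwards. Remove the piece from $y$ to $z$, and attach its image under $\gamma$ at the end. The result has the same length, runs from $z$ to $\gamma z$, and follows $\sigma$. Joining $y_0$ to $z$ and $\gamma z$ to $\gamma y_0$ by geodesics of $X$ proves \eqref{eq:dom}, with $C$ equal to twice the diameter of $Y$ in $X$.
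\end{proof}

\section{The second variation at a billiard trajectory}\label{sec:second}

\subsection{The Morse index and convexity}

In this subsection $Q\subset M$ is any compact connected domain with smooth boundary, and $\wt Q$ is its preimage in $X$. Let $\nu$ be the unit normal pointing into $Q$, and put $\second(w,w)=\ang{\nabla_w\nu,w}$. With this convention $\second\ge0$ on the boundary of a convex scatterer.

Let $c$ be a unit speed billiard trajectory with transversal reflections at times $t_i$, making angles $\theta_i$ with the normal. We recall the following from \cite[Sections 2, 4.1 and 5.1]{WYZ}, in the case of zero potential. A piecewise smooth field $Z$ along $c$, continuous away from the $t_i$, arises from a variation through reflected paths exactly when there are numbers $\mu_i$ such that
\[
w_i:=Z(t_i-)+\mu_i\dot c(t_i-)=Z(t_i+)+\mu_i\dot c(t_i+)
\]
is tangent to $\pa Q$. The vector $w_i$ is the velocity of the reflection point. If $Z$ vanishes at the endpoints, the second variation of the energy is
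\begin{equation}\label{eq:second}
I(Z,Z)=\int\big(|D_tZ|^2+k|Z^\perp|^2\big)\,dt+2\sum_i\cos\theta_i\,\second(w_i,w_i).
\end{equation}
Here $-k\in\{0,-1\}$ is the curvature of $X$, and $Z^\perp$ is the part of $Z$ orthogonal to $\dot c$. The index of $I$ equals the number of conjugate points in the interior of $c$, counted with multiplicity and defined by reflected Jacobi fields.

\begin{proposition}\label{prop:index}
The following are equivalent.
\begin{enumerate}
\item No billiard trajectory with transversal reflections has conjugate points.
\item Every such trajectory has Morse index zero.
\item Every component of $X\setminus\inter\wt Q$ is convex.
\end{enumerate}
\end{proposition}

\begin{proof}
Trajectories can be extended slightly past their endpoints, so (1) and (2) are equivalent by the index theorem. If (3) holds, every term of \eqref{eq:second} is nonnegative, which gives (2).

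Assume (2), and suppose that $\second(e,e)=-\kappa<0$ for a unit vector $e$ tangent to $\pa Q$. For small $\ep>0$, let $c$ be the trajectory reflected at the base point of $e$ at time $0$, with
\[
\dot c(0\pm)=\sqrt{1-\ep^2}\,e\pm\ep\nu .
\]
The signed distance from $c(t)$ to $\pa Q$ is $\ep|t|-\frac12\kappa(1-\ep^2)t^2+O(|t|^3)$. Hence there is no other reflection for $|t|\le T:=3\ep/(2\kappa)$.

Put $\mu=\sqrt{1-\ep^2}$ and $Z(0\pm)=e-\mu\dot c(0\pm)$. These vectors have length $\ep$, and the corresponding $w$ is $e$. Extend them to $[-T,T]$ by parallel transport and multiply by $1-|t|/T$. Then \eqref{eq:second} gives
\[
I(Z,Z)=\frac{2\ep^2}{T}+O(\ep^2T)-2\ep\kappa=-\frac23\kappa\ep+O(\ep^3)<0,
\]
contradicting (2). Thus $\second\ge0$, and each component of $X\setminus\inter\wt Q$ is locally convex. (In $\HH^n$ one sees this in the Klein model.) A closed, connected, locally convex subset of $X$ is convex, because a shortest path within it is a local geodesic of $X$.
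\end{proof}

Consequently a smooth domain without conjugate points is a table, provided that one component of $X\setminus\inter\wt Q$ is compact.

\subsection{Periodic trajectories}

On a table, vanishing of the index has a global counterpart. It shows that $\ell_Q$ extends the usual marked length spectrum.

\begin{lemma}\label{lem:periodic}
Let $Q$ be a table, and let $c$ be a unit speed billiard trajectory in $\wt Q$ with $c(t+L)=\gamma c(t)$. Suppose that during one period it is reflected transversally at smooth points of $\pa K_{j_1},\dots,\pa K_{j_m}$, where $m\ge1$. Then $L=\ell_Q(\alpha)=\ell_X(\alpha)$ for $\alpha=(\gamma,j_1\cdots j_m)$.
\end{lemma}

\begin{proof}
The number $\ell_X(\alpha)$ is the infimum over $K_{j_1}\times\dots\times K_{j_m}$ of
\[
\sum_{i=1}^m d(z_i,z_{i+1}),\qquad z_{m+1}=\gamma z_1 .
\]
This function is convex on $X^m$. At the reflection points of $c$, its gradient in $z_i$ is $\dot c(t_i-)-\dot c(t_i+)=-2\cos\theta_i\,\nu$. Its derivative is therefore nonnegative in every direction pointing into the product of the scatterers. Hence $L=\ell_X(\alpha)\le\ell_Q(\alpha)\le L$.
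\end{proof}

\section{The action and plane waves}\label{sec:waves}

\subsection{Plane waves and centers}

For $y\in X$, let $S_y$ be the unit sphere of $T_yX$, with its invariant probability measure $da$. For $a\in S_y$ put
\[
f_{y,a}(z)=\lim_{t\to\infty}\big(t-d(z,\exp_y ta)\big).
\]
A \emph{plane wave} is a function $f_{y,a}+c$ with $c\in\RR$, and $\BB$ is the set of plane waves. They are $1$-Lipschitz and are permuted by the isometries of $X$. For fixed $y$, each of them is uniquely of the form $f_{y,a}+c$.

In $\RR^n$ we have $f_{y,a}(z)=\ang{a,z-y}$. We realize $\HH^n$ as the upper sheet of $\{[z,z]=-1\}$ in Minkowski space. Then the plane waves are the functions
\[
f_\xi(z)=-\log(-[z,\xi])
\]
with $\xi$ a future null vector, and $f_{y,a}=f_{y+a}$.

Call $s:\BB\to\RR$ \emph{admissible} if $s(f+c)=s(f)+c$ for all constants $c$, and $a\mapsto s(f_{y,a})$ is bounded and Borel for one, and hence every, $y$. Evaluation at a point of $X$ is an example. Put
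\[
E(t)=nt\quad\text{if }X=\RR^n,\qquad E(t)=e^{nt}\quad\text{if }X=\HH^n.
\]

\begin{lemma}[cf.\ \cite{BI10,BI13}]\label{lem:center}
For each admissible $s$ there is exactly one point $y\in X$, the \emph{center} of $s$, such that
\begin{equation}\label{eq:center}
\int_{S_y}E\big(s(f_{y,a})\big)\,a\,da=0 .
\end{equation}
For any $o\in X$, the center equals
\begin{equation}\label{eq:centerflat}
o+n\int_{S_o}s(f_{o,a})\,a\,da
\end{equation}
if $X=\RR^n$, and equals $V/\sqrt{-[V,V]}$ if $X=\HH^n$, where
\begin{equation}\label{eq:centerhyp}
V=\int_{S_o}e^{ns(f_{o,a})}(o+a)\,da .
\end{equation}
\end{lemma}

\begin{proof}
In $\RR^n$ we have $f_{o',a}=f_{o,a}-\ang{a,o'-o}$ and $n\int\ang{a,w}a\,da=w$. So the point \eqref{eq:centerflat} does not depend on $o$. It equals $o$ exactly when \eqref{eq:center} holds at $y=o$.

In $\HH^n$, the vector $V$ is the integral of $G(\xi)=e^{ns(f_\xi)}\xi$ over the section $\{[o,\xi]=-1\}$ of the null cone. Since $f_{t\xi}=f_\xi-\log t$, the function $G$ is homogeneous of degree $1-n$. The section for $o$ is mapped to the section for $o'$ by $\xi\mapsto\xi/t$, where $t=-[o',\xi]$. This map multiplies the induced metric by $t^{-2}$, so its Jacobian is $t^{1-n}$, while $G(\xi/t)=t^{n-1}G(\xi)$. Hence $V$ does not depend on $o$. It is future timelike, because $|\int e^{ns}a\,da|<\int e^{ns}\,da$. Finally, it is a multiple of $o$ exactly when \eqref{eq:center} holds at $y=o$.
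\end{proof}

By uniqueness, taking the center commutes with isometries. The next lemma is where the convexity of the scatterers enters.

\begin{lemma}\label{lem:reflection}
Let $K\subset X$ be nonempty, closed and convex. Let $s$ be admissible, and suppose that
\begin{equation}\label{eq:K}
s(f)-s(f')\le\sup_K(f-f')\qquad\text{for all }f,f'\in\BB .
\end{equation}
Then the center of $s$ lies in $K$.
\end{lemma}

\begin{proof}
Suppose that the center $y$ is not in $K$. Use Cartesian coordinates centered at $y$ if $X=\RR^n$, and the Klein model centered at $y$ if $X=\HH^n$. In these coordinates $K$ is convex and its closure misses the origin. So there are a unit vector $e$ and $\delta>0$ with $\ang{z,e}\le-\delta$ for all $z\in K$.

Let $ra=a-2\ang{a,e}e$, and take $a\in S_y$ with $\ang{a,e}>0$. For $z\in K$, in the Euclidean case,
\[
f_{y,a}(z)-f_{y,ra}(z)=2\ang{a,e}\ang{z,e}\le-2\delta\ang{a,e}.
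\]
In the Klein model $f_{y,a}(z)=-\log(1-\ang{z,a})+\frac12\log(1-|z|^2)$ and $0<1-\ang{z,a}<2$, so
\[
f_{y,a}(z)-f_{y,ra}(z)=\log\Big(1+\frac{2\ang{a,e}\ang{z,e}}{1-\ang{z,a}}\Big)\le\log\big(1-\delta\ang{a,e}\big).
\]
In either case \eqref{eq:K} gives $s(f_{y,a})<s(f_{y,ra})$. Since $E$ is strictly increasing,
\[
\int_{S_y}E\big(s(f_{y,a})\big)\ang{a,e}\,da
=\int_{\ang{a,e}>0}\Big(E\big(s(f_{y,a})\big)-E\big(s(f_{y,ra})\big)\Big)\ang{a,e}\,da<0 .
\]
This contradicts \eqref{eq:center}.
\end{proof}

\subsection{The potential of a dominating system}

Fix a dominating system of mirrors, with $x_0$, $y_0$ and $C$ as in \eqref{eq:dom}. For $x\in\wt N$ and $f\in\BB$, define
\begin{equation}\label{eq:S}
S(x,f)=\inf_{\gamma,\sigma}\Big\{d_N(\gamma x_0;\sigma;x)+\sup_{y\in X}\big(f(y)-d_X(\gamma y_0;\sigma;y)\big)\Big\},
\end{equation}
where $\gamma$ ranges over $\Gamma$ and $\sigma$ over all words. This is a sum of two actions with the same reflections. The first is computed in $\wt N$ and ends at the point $x$. The second is computed in $X$ and is Legendre transformed at its final point. The supremum is finite, since it is at most $f(\gamma y_0)$.

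\begin{lemma}\label{lem:potential}
The function $S$ has the following properties.
\begin{enumerate}
\item $S(x,\cdot)$ is real valued and admissible for every $x$.
\item $S(\cdot,f)$ is $1$-Lipschitz for every $f$.
\item $S(\gamma x,f\circ\gamma^{-1})=S(x,f)$ for all $\gamma\in\Gamma$.
\item If $x\in A_j$, then $S(x,f)-S(x,f')\le\sup_{K_j}(f-f')$ for all $f,f'\in\BB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\diam N$. Given $x$, choose $\gamma'$ such that $\gamma'x_0$ is joined to $x$ by a path of length at most $D$. The term of \eqref{eq:S} with $\gamma=\gamma'$ and $\sigma$ empty gives $S(x,f)\le f(\gamma'y_0)+D$. For the opposite bound, take any $\gamma$ and $\sigma$. By \eqref{eq:dom} and equivariance,
\[
d_X(\gamma y_0;\sigma;\gamma'y_0)\le d_N(\gamma x_0;\sigma;\gamma'x_0)+C\le d_N(\gamma x_0;\sigma;x)+D+C.
\]
Taking $y=\gamma'y_0$ in the supremum, we conclude that
\[
|S(x,f)-f(\gamma'y_0)|\le D+C .
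\]
So $a\mapsto S(x,f_{o,a})$ is bounded. It is a countable infimum of lower semicontinuous functions, and hence Borel. Clearly $S(x,f+c)=S(x,f)+c$. This proves (1).

Each term of \eqref{eq:S} is $1$-Lipschitz in $x$ on the component of $\wt N$ where it is finite, which gives (2). The action of $\Gamma$ permutes the terms, which gives (3).

For (4), let $x\in A_j$, and compare the terms for $(\gamma,\sigma j)$ and $(\gamma,\sigma)$. By \eqref{eq:addN}, their first summands are equal. By \eqref{eq:addX}, and because $\sup_y(f(y)-d(z,y))=f(z)$,
\begin{align*}
\sup_{y\in X}\big(f(y)-d_X(\gamma y_0;\sigma j;y)\big)
&=\sup_{z\in K_j}\big(f(z)-d_X(\gamma y_0;\sigma;z)\big)\\
&\le\sup_{K_j}(f-f')+\sup_{z\in X}\big(f'(z)-d_X(\gamma y_0;\sigma;z)\big).
\end{align*}
Thus $S(x,f)$ is at most $\sup_{K_j}(f-f')$ plus the $(\gamma,\sigma)$ term of $S(x,f')$. Now take the infimum over $(\gamma,\sigma)$.
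\end{proof}

\begin{remark}
In $\RR^n$, with $f=\ang{a,\cdot}$ and $f'=\ang{b,\cdot}$, the right side of (4) is the support function of $K_j$ evaluated at $a-b$. This is the generating function, in momentum variables, of a reflection from direction $b$ into direction $a$.
\end{remark}

\subsection{The comparison map}

For a linear map $L$ between $n$-dimensional Euclidean spaces, let $\|L\|_1$ be the sum of its singular values. This is a norm. By the inequality of arithmetic and geometric means, $\|L\|_1\le n$ implies $|\det L|\le1$, and equality then holds only if $L$ is an isometry.

\begin{proposition}\label{prop:map}
For every dominating system of mirrors there is a $\Gamma$-equivariant, locally Lipschitz map $F:\wt N\to X$ such that
\[
F(A_j)\subset K_j\quad\text{for all }j,\qquad \|dF\|_1\le n\quad\text{almost everywhere.}
\]
\end{proposition}

\begin{proof}
Let $F(x)$ be the center of $S(x,\cdot)$. It is equivariant by Lemma~\ref{lem:potential}(3). It is locally Lipschitz by Lemma~\ref{lem:potential}(2) and the formulas \eqref{eq:centerflat} and \eqref{eq:centerhyp}. Lemma~\ref{lem:potential}(4) and Lemma~\ref{lem:reflection} give $F(A_j)\subset K_j$.

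Fix $o\in X$. By the theorems of Rademacher and Fubini, almost every $x$ has the property that $S(\cdot,f_{o,a})$ is differentiable at $x$ for almost every $a$. This property does not depend on $o$, since a change of $o$ only reparametrizes the sphere smoothly and adds constants to the plane waves. Fix such an $x$, and now take $o=F(x)$. Let $p_a$ be the differential of $S(\cdot,f_{o,a})$ at $x$, so that $|p_a|\le1$.

By dominated convergence we may differentiate \eqref{eq:centerflat} and \eqref{eq:centerhyp} under the integral sign. In the Euclidean case this gives
\begin{equation}\label{eq:dF}
dF_x(w)=n\int_{S_o}p_a(w)\,a\,d\mu(a)
\end{equation}
with $d\mu=da$. In the hyperbolic case, $V(x)=mo$, where $m=\int e^{nS(x,f_{o,a})}\,da$. The vector $dF_x(w)$ is the component of $dV_x(w)/m$ tangent to $\HH^n$ at $o$. This is again \eqref{eq:dF}, now with $d\mu=m^{-1}e^{nS(x,f_{o,a})}\,da$.

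In both cases $\mu$ is a probability measure, and the rank one map $w\mapsto p_a(w)a$ has norm $\|\cdot\|_1$ at most $1$. Hence $\|dF_x\|_1\le n$.
\end{proof}

\section{The volume theorem}\label{sec:volume}

We now apply Proposition~\ref{prop:map}, first with fixed endpoints and then with periodic boundary conditions. Both applications rest on the following version of a known lemma \cite{BCG,BI10}. We include the proof because of the boundary.

\begin{lemma}\label{lem:volume}
Let $N$ and $Q\subset M$ be Riemannian manifolds with boundary. Let $F:N\to M$ be a Lipschitz map with $\|dF\|_1\le n$ almost everywhere. Suppose that $F(N)\supset\inter Q$ and $F(\pa N)\cap\inter Q=\emptyset$. Then $\vol N\ge\vol Q$, and in case of equality $F$ is an isometry of $N$ onto $Q$.
\end{lemma}

\begin{proof}
By the area formula,
\[
\vol N\ge\int_N\Jac F=\int_M\#F^{-1}(q)\,dq\ge\vol Q .
\]
Suppose that equality holds. Then $dF$ is an isometry almost everywhere, so $F$ is $1$-Lipschitz on small balls in $\inter N$. Moreover, almost every point of $Q$ has one preimage, and almost every point outside $Q$ has none. Hence $\vol F(U)=\vol U$ for all open $U\subset N$, and $F(N)\subset Q$.

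Let $p\in\inter N$. For small $r$ we obtain $\vol B(p,r)\le\vol(Q\cap B(F(p),r))$. At a point of $\pa Q$, the upper density of the Lipschitz domain $Q$ is less than one. So $F(p)\in\inter Q$, and $F$ maps $\inter N$ onto $\inter Q$.

If $B(p,r)$ and $B(p',r)$ are small disjoint balls in $\inter N$, then in the same way
\begin{equation}\label{eq:balls}
\vol B(p,r)+\vol B(p',r)\le\vol\big(B(F(p),r)\cup B(F(p'),r)\big).
\end{equation}
Letting $r\to0$ shows that $F$ is injective on $\inter N$. It is therefore a homeomorphism onto $\inter Q$, by invariance of domain.

Next let $p$ and $p'$ lie in a small neighborhood of a given interior point, and let $r$ be half their distance. If $F(p)$ and $F(p')$ were within distance $r$ of each other, the two balls on the right of \eqref{eq:balls} would share a ball of radius $r/2$. This is impossible for small $r$. So $F^{-1}$ is locally Lipschitz. Its differential is an isometry almost everywhere, and so it too is locally $1$-Lipschitz.

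Thus $F:\inter N\to\inter Q$ is bijective and locally preserves distance. It is a Riemannian isometry by the Myers--Steenrod theorem. It extends to the metric completions, which are $N$ and $Q$.
\end{proof}

\subsection{The volume theorem for fixed endpoints}

Here $\Gamma$ is trivial. Let $\Omega\subset X$ be a bounded domain with Lipschitz boundary. Let $K_1,\dots,K_m\subset\Omega$ be disjoint compact convex sets with nonempty interior, and put
\[
Q=\overline\Omega\setminus\bigcup_j\inter K_j .
\]
Let $N$ be a Riemannian manifold with boundary such that
\[
\pa N=\pa\Omega\sqcup A_1\sqcup\dots\sqcup A_m .
\]
By this we mean that each part is a union of components of $\pa N$, and that the first part is identified with $\pa\Omega$ by a homeomorphism. The topology of $N$ and of the $A_j$ is otherwise arbitrary.

\begin{theorem}[Volume theorem with fixed endpoints]\label{thm:fixed}
Suppose that $d_N(p;\sigma;p')\ge d_X(p;\sigma;p')$ for all $p,p'\in\pa\Omega$ and all words $\sigma$ in $\{1,\dots,m\}$, including the empty word. Then $\vol N\ge\vol Q$. If equality holds, there is an isometry $N\to Q$ that is the identity on $\pa\Omega$ and maps $A_j$ to $\pa K_j$.
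\end{theorem}

The hypothesis holds in particular if $d_N\ge d_Q$ on the same data. For $m=0$ this is the known minimal filling property of Euclidean and hyperbolic domains \cite{Gr,BCG,BI13}.

\begin{proof}
Let $P\subset\pa\Omega$ be countable and dense. Add the points of $P$ to the alphabet, with $A_p=K_p=\{p\}$, and take $x_0=y_0\in P$. A word in the larger alphabet can be cut at its letters in $P$. Both $d_N$ and $d_X$ are additive over the resulting pieces, so \eqref{eq:dom} holds with $C=0$.

Proposition~\ref{prop:map} gives a map $F:N\to X$ with $F(A_j)\subset K_j$. It is the identity on $P$, and hence on $\pa\Omega$. In particular $F(\pa N)$ misses $\inter Q$.

Suppose that some $q\in\inter Q$ is not in $F(N)$. Then $F|_{\pa N}$ represents zero in $H_{n-1}(X\setminus\{q\};\mathbb Z/2)$. Each $A_j$ contributes zero to this class, because it is mapped into the contractible set $K_j$. But $\pa\Omega$ contributes the generator, a contradiction. Now apply Lemma~\ref{lem:volume}.
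\end{proof}

\subsection{The volume theorem for closed paths}

\begin{theorem}[Volume theorem for closed paths]\label{thm:periodic}
Let $Q$ be a Euclidean or hyperbolic table of dimension $n\ge2$, and let $N$ be a Riemannian manifold with boundary marked by $Q$. If $\ell_N(\alpha)\ge\ell_Q(\alpha)$ for every itinerary $\alpha$, then
\[
\vol N\ge\vol Q .
\]
If equality holds, there is an isometry $N\to Q$ with an equivariant lift that maps each $A_j$ into $K_j$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:anchor} and Proposition~\ref{prop:map} give an equivariant map $F:\wt N\to X$ with $F(A_j)\subset K_j$ and $\|dF\|_1\le n$. It descends to a Lipschitz map $N\to M$, which we also call $F$.

Join $\wt\phi(x)$ to $F(x)$ by the geodesic of $X$. This homotopy is equivariant. For $x\in A_j$ it stays in $K_j$, by convexity. It therefore descends to a homotopy from $\phi$ to $F$ during which the image of $\pa N$ never meets $\inter Q$. So $F$ has degree $1$ modulo $2$ over $\inter Q$, and its image contains $\inter Q$. Lemma~\ref{lem:volume} completes the proof.
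\end{proof}

\begin{remark}
Rescaling the metric of $N$ gives, for every marked $N$,
\[
\vol N\ge\Big(\inf_{\ell_Q(\alpha)>0}\frac{\ell_N(\alpha)}{\ell_Q(\alpha)}\Big)^{n}\vol Q .
\]
By Proposition~\ref{prop:index}, the theorem applies to every smooth compact domain in $M$ whose billiard has no conjugate points, provided that one scatterer is compact.

Some such hypothesis is needed. Drill a long thin well into a scatterer of a Sinai table. A path that enters the well and reaches the bottom can be shortened by a fixed amount, by turning back at the wall. One may therefore shrink the metric slightly near the bottom, which lowers the volume without changing any of the lengths $\ell(\alpha)$.
\end{remark}

Between two Sinai tables, only a combinatorial marking is required.

\begin{corollary}[Marked length rigidity of Sinai tables]\label{cor:sinai}
Let $Q\subset\RR^n/\Gamma$ and $Q'\subset\RR^n/\Gamma'$ be Sinai tables, $n\ge2$. Identify their itineraries by means of an isomorphism $\Gamma'\to\Gamma$ and an equivariant bijection $K_j'\mapsto K_j$ of the scatterers.
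\begin{enumerate}
\item If $\ell_{Q'}\ge\ell_Q$, then $\vol Q'\ge\vol Q$.
\item If $\ell_{Q'}=\ell_Q$, then there is an isometry of $\RR^n$ that induces the given isomorphism of lattices and maps each $K_j'$ onto $K_j$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $B$ be the linear map extending the isomorphism. The scatterers are compact, so $\Gamma$ permutes them freely, and we may choose points $p_j\in K_j$ equivariantly. The function equal to $p_j-Bx$ on each $K_j'$ is continuous and $\Gamma'$-periodic. By Tietze's theorem it extends to a continuous periodic function $\psi$ on $\RR^n$.

The map $B+\psi$ induces a map of tori of degree $\pm1$, and it sends $K_j'$ to $p_j$. Its restriction to $Q'$ is therefore a marking, with $A_j=\pa K_j'$. Theorem~\ref{thm:periodic} gives (1).

Under the hypothesis of (2), we may apply (1) in both directions, so the volumes are equal. We obtain an equivariant isometry $\wt Q'\to\wt Q$ that maps $\pa K_j'$ onto $\pa K_j$. Since $\inter\wt Q'$ is a connected open subset of $\RR^n$, this isometry is the restriction of an isometry of $\RR^n$.
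\end{proof}

\subsection{Conjugacies of billiard maps}

Call a Riemannian manifold $N$ with smooth boundary \emph{dispersing} if $\second>0$ on $\pa N$ and every geodesic in the interior reaches the boundary in finite time. Its collision space is
\[
\CC_N=\{(x,p)\in T\pa\wt N:\ |p|\le1\},
\]
with the one-form $\lambda_N=\ang{p,dx}$. Given $(x,p)\in\CC_N$, follow the geodesic whose initial velocity is the inward unit vector with tangential part $p$. It next meets the boundary, possibly tangentially, at a time $\tau_N(x,p)>0$. The \emph{billiard map} $T_N$ records the point of arrival and the tangential part of the velocity there.

\begin{definition}\label{def:conj}
Let $Q$ be a dispersing table with compact, pairwise disjoint scatterers, and let $N$ be dispersing and marked by $Q$. A \emph{contact conjugacy} is an equivariant $C^1$ diffeomorphism $\Phi:\CC_N\to\CC_Q$ that maps the part over $A_j$ onto the part over $\pa K_j$, and satisfies
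\[
\Phi\circ T_N=T_Q\circ\Phi,\qquad
\Phi^*\lambda_Q=\lambda_N+du,\qquad
\tau_Q\circ\Phi=\tau_N+u\circ T_N-u
\]
for some $\Gamma$-invariant $C^1$ function $u$.
\end{definition}

These conditions express, on the collision spaces, that the billiard flows are conjugate by a map preserving time and the contact form.

\begin{theorem}[Conjugacy rigidity]\label{thm:conj}
If a contact conjugacy exists, then $N$ is isometric to $Q$.
\end{theorem}

\begin{proof}
The map $\Phi$ is symplectic. By Santal\'o's formula, $\vol N$ is a dimensional constant times the integral of $\tau_N$ over $\CC_N/\Gamma$ with respect to the symplectic volume, and the same holds for $Q$. Since $T_N$ preserves this volume, $\vol N=\vol Q$. By Theorem~\ref{thm:periodic}, it remains to show that $\ell_N(\alpha)\ge\ell_Q(\alpha)$ for each itinerary $\alpha=(\gamma,\sigma)$.

We may assume that $\ell_N(\alpha)<\infty$. The sets $A_j$ are disjoint. They are compact, because $\Phi$ is a homeomorphism. So the infimum $\ell_N(\alpha)$ is attained by a path $c$. If $c$ is constant, then $\gamma$ is the identity and all letters of $\sigma$ are equal, so $\ell_Q(\alpha)=0$. Otherwise parametrize $c$ by arclength, and extend it periodically using $\gamma$.

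Between two of its prescribed contacts with the boundary, $c$ is a shortest path in $\wt N$, and such paths are $C^1$ \cite{AA}. At a prescribed contact, varying the contact point along the boundary shows that the two one-sided velocities have the same tangential part. Since $\second>0$, the distance to the boundary cannot have a small positive local maximum along a geodesic. So the interior geodesic segments of $c$ have lengths bounded below, and there are finitely many in each period. On the remaining intervals $c$ lies in the boundary and is a geodesic of $\pa\wt N$.

Thus one period of $c$ is described by points $z_0,\dots,z_r=\gamma z_0$ of $\CC_N$. For each $i$, either $z_{i+1}=T_Nz_i$, or $z_i$ is joined to $z_{i+1}$ by an orbit of the geodesic flow of $\pa\wt N$ in $\pa\CC_N=\{|p|=1\}$. We transport each piece to $\wt Q$.

A piece of the first kind corresponds to the billiard segment from $\Phi(z_i)$ to $\Phi(z_{i+1})$. Its length exceeds that of the original piece by $u(z_{i+1})-u(z_i)$.

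For a piece of the second kind, recall that the geodesic flow is the Hamiltonian flow of $H=|p|^2/2$. Along $\pa\CC_N$, the differential of $H_Q\circ\Phi$ is a positive multiple of $dH_N$. As $\Phi$ is symplectic, it takes the orbit to a positively reparametrized orbit of the geodesic flow of $\pa\wt Q$. The length of a boundary arc is the integral of $\lambda$ along its orbit. So the length again increases by $u(z_{i+1})-u(z_i)$.

The transported pieces form a path in $\wt Q$ with itinerary $\alpha$. Its length is
\[
\ell_N(\alpha)+u(\gamma z_0)-u(z_0)=\ell_N(\alpha).
\]
Hence $\ell_Q(\alpha)\le\ell_N(\alpha)$, as required.
\end{proof}

\end{document}
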